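\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Ithm}{Theorem}
\newtheorem{Icor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{Irem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fP}{\mathfrak P}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Lam}{\Lambda}
\newcommand{\bs}{\backslash}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Sel}{\mathrm{Sel}}
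\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[The anticyclotomic main conjecture]{On the anticyclotomic main conjecture for modular forms without residual hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove the anticyclotomic main conjecture studied by Bertolini--Darmon and Chida--Hsieh, up to a power of $p$, in every even weight and at every good ordinary prime $p$ unramified in the imaginary quadratic field. Eisenstein primes and $p=2$ are included.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
In this article we prove both divisibilities in the definite anticyclotomic main conjecture, after inverting $p$, with no assumption on the residual Galois representation. We begin by recalling the conjecture in the setting of Chida and Hsieh \cite{CH2}.

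Let $f\in S_k(\Gamma_0(N))$ be a newform of even weight $k\ge2$, and let $K$ be an imaginary quadratic field of discriminant $-D_K$. Write $N=N^+N^-$, where the primes dividing $N^+$ split in $K$ and those dividing $N^-$ do not. We assume
\begin{equation}\tag{ST}\label{ST}
N^-\text{ is square-free, with an odd number of prime factors, all inert in }K.
\end{equation}
Let $p\nmid ND_K$ be a prime and fix $\mathbf C\simeq\overline\Q_p$. Let $E/\Q_p$ be generated by the Fourier coefficients $a_n(f)$, with ring of integers $\cO$ and uniformizer $\varpi$. We assume
\begin{equation}\tag{ord}\label{ordinary}
a_p(f)\in\cO^\times .
\end{equation}
Let $(\rho,V)$ be the self-dual twist of the Galois representation of $f$, so that $\det\rho$ is the cyclotomic character $\e$. Let $V^+\subset V$ be the $G_{\Q_p}$-stable line on which inertia acts by $\e^{k/2}$. Choose any stable lattice $T_f\subset V$, put $A_f=V/T_f$, and let $A_f^+$ be the image of $V^+$. Let $K_\infty/K$ be the anticyclotomic $\Z_p$-extension, $\Gamma$ its Galois group and $\Lam=\cO[[\Gamma]]$. The minimal Selmer group is
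\[
\Sel(K_\infty,A_f)=\ker\Big\{H^1(K_\infty,A_f)\to\prod_{v\nmid p}H^1(K_{\infty,v},A_f)\times\prod_{v\mid p}H^1(K_{\infty,v},A_f/A_f^+)\Big\}.
\]
On the analytic side there is a theta element $\theta_\infty\in\Lam$, constructed from Gross points \cite{CH1}; see \S\ref{S:def}. The value of $L_p(K_\infty,f)=\theta_\infty^2$ at a character $\chi$ of finite order is an explicit non-zero multiple of $L(f/K,\chi,k/2)$. The main conjecture compares $L_p(K_\infty,f)$ with the characteristic ideal of the Pontryagin dual of the Selmer group.

\begin{Ithm}\label{T:A}
Assume \eqref{ST} and \eqref{ordinary}. Then $\Sel(K_\infty,A_f)$ is $\Lam$-cotorsion, and
\[
\mathrm{char}_\Lam\,\Sel(K_\infty,A_f)^\vee=(L_p(K_\infty,f))\quad\text{in }\Lam[1/p].
\]
\end{Ithm}

\begin{Irem}
(1) The prime $p$ may be split or inert, anomalous, smaller than $k$, or equal to $2$. The residual representation may be reducible, and it may be unramified at primes dividing $N$.

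(2) The inclusion $\supset$ was proved by Bertolini--Darmon \cite{BD} and Pollack--Weston \cite{PW} in weight two, and in \cite{CH2} in higher weight under the hypotheses called $(\mathrm{CR}^+)$ and (PO) there. Cases of equality come from Skinner--Urban \cite{SU}, Bertolini--Longo--Venerucci \cite{BLV} and Longo--Pati--Vigni \cite{LPV}. These works require $p$ to be odd and the residual representation to be irreducible, with further conditions on its image and ramification. The anticyclotomic theorems at Eisenstein primes in \cite{CGLS,CGS,KY} concern root number $-1$ and split $p$.

(3) We do not compare $\mu$-invariants. At an Eisenstein prime the algebraic $\mu$-invariant depends on the lattice $T_f$, whereas the assertion of Theorem~\ref{T:A} does not.

(4) We use Mok's classification \cite{Mok} for $\mathrm U(2,2)$. For the results on which it was originally conditional, see \cite{AGIKMS,HD}.
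\end{Irem}

\begin{Icor}\label{C:A}
The algebraic and analytic $\lambda$-invariants are equal. The main conjecture holds in $\Lam$ whenever the two $\mu$-invariants are equal.
\end{Icor}

For example, both $\mu$-invariants vanish under $(\mathrm{CR}^+)$ and (PO), by \cite[Theorem C]{CH1} and \cite[Corollary 1]{CH2}. Specializing Theorem~\ref{T:A} gives the rank zero case of the Bloch--Kato conjecture, in both directions, throughout the tower.

\begin{Icor}\label{C:B}
Let $\chi$ be a character of $\Gamma$ of finite order. Then
\[
L(f/K,\chi,k/2)\ne0\iff H^1_f(K,V\otimes\chi)=0 .
\]
In general, $L_p(K_\infty,f)$ vanishes at $\chi$ to order at least $\dim H^1_f(K,V\otimes\chi)$.
\end{Icor}

The residual hypotheses in \cite{BD,CH2} serve the level raising on which their Euler system rests. We use no level raising, and Euler systems enter only through Nekov\'a\v r's parity theorem. Instead we adjoin to $\Lam$ finitely many variables, each a limit of tamely ramified ring class characters. Over the larger ring there are a theta element $\theta_S$ and a characteristic element $\Delta_S$. The proof then has two parts.

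The first part is qualitative: at a general zero of $\theta_S$ the Selmer group is non-zero (Theorem~\ref{T:class}). We lift $f$ from a definite $\mathrm U(2)$ to $\mathrm U(2,2)$ by theta series. The singular Fourier coefficients of the lift are multiples of $\theta_S$. Among its other coefficients are the values of the quaternionic form itself, so the lift is visibly non-zero. At a zero of $\theta_S$ we thus obtain congruences with cusp forms, and from them a Selmer class.

The second part recovers both divisibilities, with multiplicities, from this implication. At a point where the Selmer group has dimension two, one more variable makes $\Delta_S$ the square of a regular parameter. Then $\theta_S$ must be a power of that parameter. The exponent is one, as we see from an Euler factor which appears on both sides when the new variable is set to zero. Selmer groups of larger dimension are treated by induction.

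Several ingredients come from earlier work. Limits of tame ring class characters, combined with a theta lift from a definite $\mathrm U(2)$ having one coefficient of bounded valuation, are used in OpenAI's work on the Selmer converse \cite{OA}, explained in \cite{BT}. There the target is $\mathrm U(3,1)$ over a real quadratic field. We borrow these ideas but use no result of \cite{OA}. The cuspidality of the lift is a $p$-adic form of the tower property of Rallis \cite{Ra}. Galois cohomology along an ultrafilter is due to Sweeting \cite{Sw}. The construction of classes follows Ribet \cite{Ri}, Skinner--Urban \cite{SU} and Bella\"\i che--Chenevier \cite{BC}, and our use of self-duality follows \cite{MR,KMR}.

In \S\ref{S:Sel} we introduce the extra variables and study Selmer groups over them, and in \S\ref{S:def} we do the same for theta elements. In \S\ref{S:Herm} we collect what we need about Hermitian modular forms. The theta lift is constructed in \S\ref{S:lift} and the Selmer classes in \S\ref{S:class}. The main results are proved in \S\ref{S:main}.

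\subsubsection*{Notation}
Reciprocity maps send uniformizers to geometric Frobenius elements, and $\e$ has Hodge--Tate weight $1$. We write $c$ for complex conjugation, $\Nm$ for norms and $\cO_p=\cO_K\otimes\Z_p$. Let $\alpha$ be the unit root of $X^2-a_p(f)X+p^{k-1}$. Define $\nu:\Q_p^\times\to\cO^\times$ by $\nu(p)=\alpha$ and $\nu(a)=a^{k/2-1}$ for $a\in\Z_p^\times$. Then $G_{\Q_p}$ acts on $V^+$ by $\nu\e$ and on $V^-=V/V^+$ by $\nu^{-1}$.

We fix a finite set $\Sigma\not\ni p$ of primes containing the divisors of $ND_K$ and at least one split prime. We also fix a non-principal ultrafilter on the positive integers. Limits over $n$, and the words ``almost all $n$'', refer to this ultrafilter. Coefficients are extended from $E$ to finite extensions when necessary.

\section{Selmer groups}\label{S:Sel}
\subsection{Auxiliary primes}
Let $T$ be the torus $K^\times/\Q^\times$. For a finite set $Z$ of split primes outside $\Sigma\cup\{p\}$, let $U_Z\subset T(\A_f^p)$ be the product of the groups $1+\ell\Z_\ell\subset\Q_\ell^\times\simeq T(\Q_\ell)$ for $\ell\in Z$ and of the maximal compact subgroups at the other primes. Put
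\[
\Cl_Z=T(\Q)\bs T(\A_f)/U_Z .
\]
This is a quotient of $G_K$, and it surjects onto $\Gamma$. Let $h_0$ be the class number of $K$ multiplied by $\#\cO_K^\times$. For each $\ell$ there is a homomorphism $\Cl_{\{\ell\}}\to\F_\ell^\times$ which is unramified outside $\ell$ and is the $h_0$-th power on the inertia group $\F_\ell^\times$. We compose it with a surjection $\F_\ell^\times\to\Z_p/(\ell-1)$ and call the result $\lambda_\ell$.

Let $\cG$ be the ultrapower of $G_K$. It contains $G_K$ diagonally, and $\rho$ and $\e$ extend to it by taking limits.

\begin{defn}
An \emph{auxiliary prime} $\fl$ is a sequence of split primes $\ell_n=w_n\bar w_n$ outside $\Sigma\cup\{p\}$ such that $\lim\ell_n=1$ in $\Z_p$, and such that the eigenvalues $\delta^{\pm1}$ of $\lim\rho(\Fr_{w_n})$ are not roots of unity. The sequences $(w_n)$ and $(\bar w_n)$ are the two \emph{places} above $\fl$. A \emph{family} is a set $S=\{\fl_1,\dots,\fl_r\}$ of auxiliary primes, $r\ge0$, whose $n$-th terms are distinct. The set of $n$-th terms is denoted by $S_n$.
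\end{defn}

The projection to $\Gamma$ and the limits of the $\lambda_{\ell_n}$ give a homomorphism
\[
\lambda_S:\cG\to\Gamma_S=\Gamma\times\Z_p^r .
\]
Put $\Lam_S=\cO[[\Gamma_S]]=\Lam[[y_1,\dots,y_r]]$. The ring $\Lam_S[1/p]$ is regular, factorial and Jacobson. A \emph{point} of $S$ is a continuous character $\chi:\Gamma_S\to\overline\Q_p^\times$. It defines a maximal ideal $\fm_\chi$ of $\Lam_S[1/p]$ and a representation $V_\chi=V\otimes\chi^{-1}$ of $\cG$. We call $\chi$ \emph{regular} if
\begin{itemize}
\item[(R1)] it is non-trivial on inertia at each $\fl_i$, that is, $\chi(1+y_i)^{h_0}\ne1$;
\item[(R2)] for each $w\mid p$, the characters $V_\chi^+,1,\e,V_\chi^-$ of $G_{K_w}$ are distinct.
\end{itemize}
These conditions are Zariski open. A prime ideal of $\Lam_S[1/p]$ is \emph{regular} if it is contained in $\fm_\chi$ for a regular $\chi$.

\begin{lm}\label{L:image}
\begin{enumerate}
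\item Every character of $\Gamma$ satisfies \textup{(R2)}.
\item The image of $(\rho,\lambda_S)$ is open in $\rho(G_K)\times\Gamma_S$. In a suitable basis, $\rho(G_K)$ contains $\diag(\delta,\delta)$ and $\diag(\delta,\delta^{-1})$ for all $\delta\in\Z_p^\times$ near $1$.
\item Let $\cG_0=\ker(\rho,\lambda_S)$. For every point $\chi$, the restriction $H^1(\cG,V_\chi)\to\mathrm{Hom}_\cG(\cG_0,V_\chi)$ is injective.
\end{enumerate}
\end{lm}
\begin{proof}
(1) The complex absolute value of $\alpha$ is $p^{(k-1)/2}$, so $V^+_\chi\neq V^-_\chi$. Any other coincidence gives $\chi_w^{\pm1}=(\nu\circ\Nm)\e^j$ with $j\in\Z$. If $p$ is inert, evaluation at $p$ gives $\alpha^2=1$, which is false. If $p$ splits, let $a$ generate $w^{h_0}$. Then $\chi_w(a/\bar a)=1$, while $\nu\e^j(a/\bar a)$ has complex absolute value $p^{h_0(1/2-j)}\neq1$.

(2) The image is closed, by a diagonal argument. By \eqref{ST}, $f$ has no complex multiplication, so $\rho$ is absolutely irreducible on every open subgroup. Hence the Lie algebra of $\rho(G_K)$ is $\mathfrak s\oplus\Q_p$, with $\mathfrak s$ semisimple and $\Q_p$ acting by scalars. Inertia at a divisor of $N^-$ gives a non-zero nilpotent element of $\mathfrak s$, hence an $\mathfrak{sl}_2$-triple. This proves the second assertion. The inertia groups at $p$ and $S$ show that $(\e,\lambda_S)$ has open image. Since $\mathfrak s=[\mathfrak s,\mathfrak s]$, the first assertion follows.

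(3) By (2), a central element of $\cG/\cG_0$ acts on $V_\chi$ by a scalar different from $1$. So $H^1(\cG/\cG_0,V_\chi)=0$.
\end{proof}

\subsection{Selmer complexes}\label{SS:complex}
Let $M=T_f\otimes\Lam_S(\lambda_S^{-1})$. Choose open ideals $\mathfrak a_n\to0$ of $\Lam_S$ such that the $n$-th term of $\lambda_S$ is defined modulo $\mathfrak a_n$. Then $M/\mathfrak a_n$ is a $G_K$-module unramified outside $\Sigma\cup\{p\}\cup S_n$. Form its Selmer complex \cite{Ne} with the following local conditions: the cohomology of $(T_f\cap V^+)\otimes\Lam_S/\mathfrak a_n$ above $p$, the unramified cohomology of $T_f^{I_w}\otimes\Lam_S/\mathfrak a_n$ above $\Sigma$, and no condition above $S_n$.

These complexes are perfect. The ranks of their minimal representatives are bounded, because $\#S_n$ is. Taking limits of the matrices of the differentials gives a perfect complex $C_S$ over $\Lam_S$. Modulo any open ideal, it agrees with the $n$-th Selmer complex for almost all $n$. Local complexes and localization maps are patched in the same way. Local duality, the global reciprocity law and the Poitou--Tate sequence pass to the limit, since they hold with finite coefficients (compare \cite{Sw}).

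A class in $H^1(\cG,V_\chi)$ is \emph{admissible} if a non-zero multiple of it has an integral cocycle which, modulo each power of $p$, is a limit of continuous cocycles on $G_K$ unramified outside $\Sigma\cup\{p\}\cup S_n$. Let $\Sel(\chi)$ be the space of admissible classes which are unramified above $\Sigma$ and vanish in $H^1(K_w,V_\chi^-)$ for $w\mid p$. We record four formal properties.

\smallskip
(a) The specialization $C_S\otimes\chi$ has cohomology only in degrees $1$ and $2$, by irreducibility and Poitou--Tate duality. For the same reason its $H^2$ surjects onto the sum of the local $H^2$ at the places where no condition is imposed. Its Euler characteristic is zero. If (R2) holds, its $H^1$ is $\Sel(\chi)$.

Thus $C_S$ is given locally on $\Lam_S[1/p]$ by a square matrix. Let $\Delta_S$ generate the Fitting ideal of $H^2(C_S)[1/p]$; locally it is the determinant of this matrix. Let $s(P)$ be the corank of the matrix at a prime ideal $P$, and write $s(\chi)=s(\fm_\chi)$.

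\smallskip
(b) The local complex at a place above an auxiliary prime is the Koszul complex of $M$ for $\Fr-1$ and $\tau-1$, where $\tau$ generates tame inertia. It is acyclic at regular points and at the trivial character.

\smallskip
(c) Let $S'=S\cup\{\fl\}$, with new variable $y$. Modulo $y$, the complexes $C_{S'}$ and $C_S$ differ by the two-term complexes $\Fr-1:M\to M$ at the two places above $\fl$. Hence, up to a unit,
\begin{equation}\label{E:Delta}
\Delta_{S'}|_{y=0}=e_\fl^2\,\Delta_S,\qquad e_\fl=\delta+\delta^{-1}-\sigma_\fl-\sigma_\fl^{-1},\qquad\sigma_\fl=\lambda_S((\Fr_{w_n})_n).
\end{equation}
Note that $e_\fl\neq0$, because $\delta\ne1$.

\smallskip
(d) The Fitting ideal of $\Sel(K_\infty,A_f)^\vee[1/p]$ is generated by $\Delta_\emptyset$. This is the usual comparison by duality \cite[Chapter 9]{Ne}. Indeed, the groups $H^0(K_{\infty,v},A_f/A_f^+)$ are finite by Lemma~\ref{L:image}(1), and the local conditions away from $p$ differ by groups of bounded exponent. Complex conjugation shows that these ideals are stable under the involution of $\Lam$.

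\subsection{Parity}
\begin{prop}\label{P:parity}
The integer $s(P)$ is even for every regular prime ideal $P$, including $P=0$.
\end{prop}
\begin{proof}
At the trivial character we have $\Sel(1)=H^1_f(K,V)$. Nekov\'a\v r's theorem \cite[Theorem 12.2.3]{Ne} says that, for an ordinary newform of even weight and trivial character, the dimension of the Bloch--Kato Selmer group over $\Q$ has the parity of the central order of vanishing. Apply it to $f$ and to its twist by $K$. The root number over $K$ is $+1$ by \eqref{ST}, so $s(1)$ is even. It now suffices to show that $s(\chi)\equiv s(0)\pmod 2$ when $\chi$ is regular or trivial. Let $R$ be the local ring at $\chi$.

By Lemma~\ref{L:image}(3) there are finitely many elements of $\cG_0$ such that no non-zero class of $\Sel(\chi)$ vanishes on all of them. By Chebotarev's theorem they are the Frobenius elements of sequences of split places. Let $Z$ consist of these sequences and their conjugates. No variables are attached to $Z$. At $v\in Z$ the local cohomology groups of $M$ are $M$, $M^2$ and $M$. Let $C'$ be obtained from $C_S$ by imposing no condition at $Z$, and put
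\[
W=\bigoplus_{v\in Z}H^1(K_v,M)\otimes R .
\]
The module induced from $M$ to $\Q$ is the tensor product of $T_f$ with an orthogonal representation, so it is symplectic. Local duality therefore gives a perfect \emph{symmetric} form on $W$, which is free of rank $4\#Z$. The unramified classes form a Lagrangian summand $W_0$.

The map $H^1(C'\otimes\chi)\to W\otimes\chi$ is injective by the choice of $Z$, and its image is isotropic by global reciprocity. So $C'$ has corank at most $2\#Z$ at $\chi$. On the other hand, $H^2(C'\otimes R)$ surjects onto the free module $\bigoplus_ZH^2(K_v,M)\otimes R$ of rank $2\#Z$. Hence the minimal matrix of $C'\otimes R$ is the zero matrix of size $2\#Z$. It follows that $H^1(C'\otimes R)$ is a Lagrangian summand $W_1$ of $W$, whose formation commutes with base change.

The numbers $s(\chi)$ and $s(0)$ are the dimensions of the intersection of $W_0$ and $W_1$ over the residue field and the fraction field of $R$. The parity of such an intersection is constant on each of the two components of the orthogonal Grassmannian. This proves the congruence.
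\end{proof}

\subsection{Choice of auxiliary primes}
If $S\subset S'$ and $\chi$ is a point of $S$, we denote by $\chi'$ its extension which is trivial on the new factors $\Z_p$.

\begin{prop}\label{P:choice}
Let $\chi$ be a regular point of $S$ with $s(\chi)=2m>0$. Suppose that $\sigma\in\Gamma_S$ and that $\chi(\sigma)\in\Z_p^\times$ has infinite order. Then there is a family $S'=S\cup\{\fl'_1,\dots,\fl'_m\}$, with new variables $z_1,\dots,z_m$, such that
\begin{enumerate}
\item $e_{\fl'_i}=\chi(\sigma^j)+\chi(\sigma^{-j})-\sigma^j-\sigma^{-j}$ in $\Lam_S$, for some $j\geq1$;
\item over the local ring at $\chi'$, the complex $C_{S'}$ is given by a matrix of size $2m$ which is congruent to
\[
\diag(z_1,z_1,\dots,z_m,z_m)\quad\text{modulo }\ \fm_\chi+(z_1,\dots,z_m)^2 .
\]
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{L:image}(2) there are $j\geq 1$ and $g\in\cG$ such that $\lambda_S(g)=\sigma^j$ and $\rho(g)$ has eigenvalues $\chi(\sigma^{\pm j})$. Both $g$ and $g^c$ have $1$ as a simple eigenvalue on $V_\chi$. For each $g_0\in\cG_0$, Chebotarev's theorem gives an auxiliary prime whose Frobenius acts as $g_0g$ on the fields cut out by $\rho$, $\lambda_S$, $\Sel(\chi)$ and their conjugates. At each of its places $v,\bar v$, the spaces $H^1_\ur$, $H^1/H^1_\ur$ and $H^2$ for $V_\chi$ are lines.

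Let $a_1,a_2\in\Sel(\chi)$ be independent, and consider the homomorphism
\[
\cG_0\to V_\chi^2\oplus V_{\chi^{-1}}^2,\qquad g_0\mapsto\big(a_1(g_0),a_2(g_0),\rho(c)a_1(g_0^c),\rho(c)a_2(g_0^c)\big).
\]
The representations $V_\chi$ and $V_{\chi^{-1}}$ are absolutely irreducible, with different determinants. By Lemma~\ref{L:image}(3) the image spans the target, so it is a Zariski dense subgroup. We can therefore choose $g_0$ so that $a_1,a_2$ remain independent in $H^1_\ur(K_v,V_\chi)\oplus H^1_\ur(K_{\bar v},V_\chi)$. Repeating this with the kernel of localization, we find $m$ auxiliary primes for which
\[
\Sel(\chi)\xrightarrow{\ \sim\ }\bigoplus_vH^1_\ur(K_v,V_\chi),
\]
where $v$ runs over the $2m$ new places.

Pair a class of $\Sel(\chi')$ with the conjugates of the classes in $\Sel(\chi)$. Global reciprocity shows that it is unramified at every new place. So $\Sel(\chi')=\Sel(\chi)$, and the surjection $H^2(C_{S'}\otimes\chi')\to\bigoplus_vH^2(K_v,V_\chi)$ is bijective.

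The derivative of the minimal matrix with respect to $z_i$ is the Bockstein map from $H^1$ to $H^2$, and this commutes with localization. In the Koszul complex at $v$, it sends an unramified cocycle $a$ to $\pm(\partial\tau/\partial z_i)\,a(\Fr)$. This is an isomorphism $H^1_\ur\to H^2$ if $v$ lies above $\fl'_i$, and is zero otherwise. Part (2) follows on rescaling the bases.
\end{proof}

\section{$p$-adic modular forms on definite quaternion algebras}\label{S:def}
\subsection{The ordinary form}
Let $B\supset K$ be the definite quaternion algebra of discriminant $N^-$. Put $PB=B^\times/\Q^\times$ and identify $B_p$ with $M_2(\Q_p)$. Let $\mathcal C$ be the Banach space of continuous $p$-adic functions on $PB(\Q)\bs PB(\A_f)$.

The ordinary $p$-stabilization of the Jacquet--Langlands transfer of $f$ is a $p$-adic form with values in polynomials of degree $k-2$. As in \cite{CH2}, we take its extreme coefficient, which is an element of $\mathcal C$. Its translates under $PB(\A_f^p)$ span the irreducible representation $\pi=\bigotimes_{q\ne p}\pi_q$ attached to $f$. Every $v\in\pi$ is fixed by $\sm1{\Z_p}01$ and satisfies
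\[
\sm a001v=\nu(a)v\quad(a\in\Z_p^\times),\qquad\sum_{i\bmod p}\sm pi01v=\nu(p)v .
\]
Let $I$ be the space of continuous functions $\phi$ on $\PGL_2(\Q_p)$ with $\phi(g\sm a*01)=\nu(a)\phi(g)$, on which the group acts by left translation. Supports will be regarded as subsets of $\mathbf P^1(\Q_p)$, through $g\mapsto g\infty$. Let $\phi_0\in I$ be supported on $\Z_p$ and equal to $1$ on $\sm1{\Z_p}01\sm0{-1}10$. By the adjunction formula for ordinary parts \cite[Theorem 4.4.6]{Em}, there is a $PB(\A_f)$-equivariant map
\[
j:I\otimes\pi\to\mathcal C,\qquad j(\phi_0\otimes v)=v,\qquad\|j(\phi\otimes v)\|\le\|\phi\|\,\|v\| .
\]

Choose a non-zero $\cO$-valued vector $v_0=\otimes v_q\in\pi$ as follows. If $q$ splits, $v_q$ is the new vector for an isomorphism $B_q\simeq M_2(\Q_q)$ which makes $T$ diagonal. If $q$ does not split, $v_q$ spans the line $\pi_q^{T(\Q_q)}$. For ramified $q$, this is the sum of two adjacent spherical vectors. For $q\notin\Sigma$, the vector $v_q$ is fixed by the units of a maximal order $L_q\supset\cO_K$.

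\subsection{Theta elements}
Fix $g_1\in\PGL_2(\Q_p)$ such that $T(\Q_p)$ does not fix $g_1\infty$. For a compact open subgroup $C\subset T(\Q_p)$, let $\phi_C\in I$ be supported on $Cg_1\infty$ and equal to $1$ on $Cg_1$. If $v\in\pi$ is $\cO$-valued and fixed by a compact open subgroup $U\subset T(\A_f^p)$, put
\[
\theta(v,U)=\varprojlim_C\sum_{t\in T(\Q)\bs T(\A_f)/CU}j(\phi_C\otimes v)(t)\,[t]\ \in\ \cO[[T(\Q)\bs T(\A_f)/U]].
\]
The sums are compatible as soon as $T(\Q)\cap CU=1$. A change of $g_1$ multiplies $\theta(v,U)$ by a unit. We have $\theta(tv,U)=[t]^{-1}\theta(v,U)$ for $t\in T(\A_f^p)$. If $U\subset U'$, then $\theta(v,U)$ maps to $\theta(\mathrm{tr}_{U'/U}v,U')$.

The image of $\theta(v_0,U_\emptyset)$ in $\Lam$ is the element $\theta_\infty$ of \cite{CH1,CH2}, up to a unit of $\Lam[1/p]$. Indeed, for suitable $C$ shrinking with $m$, the function $\phi_C$ is $\alpha^{-m}$ times a translate of $\phi_0$, and the sum above runs over the Gross points of conductor $p^m$. The assumption $p>k-2$ in \cite[Theorem A]{CH1} concerns the integral normalization. The evaluation at characters of finite order in \cite[\S\S3--4]{CH1} holds for every $p$. Moreover, \cite[Theorem D]{CH1}, applied with a large auxiliary coefficient prime, shows that $L(f/K,\chi,k/2)\ne0$ for all but finitely many such characters. Hence
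\begin{equation}\label{E:nonzero}
\theta_\infty\ne0 .
\end{equation}

For $q\notin\Sigma\cup\{p\}$, the translates of $v_q$ are indexed by the vertices of the tree of $\PGL_2(\Q_q)$. Given a set $Z$ as in \S\ref{S:Sel}, define $v_Z$ by replacing $v_\ell$, for each $\ell\in Z$, with a neighbour lying off the apartment of $T$. Put $\theta_Z=\theta(v_Z,U_Z)\in\cO[[\Cl_Z]]$. For a family $S$, let $\theta_S\in\Lam_S$ be the limit of the images of $\theta_{S_n}$. Of the $\ell+1$ neighbours of $v_\ell$, two lie on the apartment, and $\F_\ell^\times$ permutes the others simply transitively. The Hecke relation therefore gives
\begin{equation}\label{E:theta}
\theta_{S\cup\{\fl\}}|_{y=0}=e_\fl\,\theta_S .
\end{equation}
In particular, $\theta_S\ne0$ for every family.

\begin{prop}\label{P:periods}
There is an integer $c_0$, independent of $Z$, with the following property. Let $b\in PB(\A_f^p)$, and let $U=\prod U_q$ be an open subgroup of $U_Z$ fixing $bv_0$. Then the image of $p^{c_0}\theta(bv_0,U)$ in $\cO[[\Cl_Z]]$ lies in the ideal generated by $\theta_Z$ and the elements $\mathcal N_\ell=\sum_{t\in\F_\ell^\times}[t]$, $\ell\in Z$.
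\end{prop}
\begin{proof}
We compute the trace of $bv_0$ from $U$ to $U_Z$, one prime at a time.

Let $q\notin\Sigma\cup Z$. An orbit of the maximal compact subgroup of $T(\Q_q)$ on the tree consists of all vertices with a given distance from, and a given projection to, its fixed set. By the Hecke relation and induction on the distance, the sum over an orbit lies in $\cO[T(\Q_q)]v_q$. For $\ell\in Z$, the same induction shows that the sum over an orbit of $1+\ell\Z_\ell$ lies in the $\cO[T(\Q_\ell)]$-span of $v_\ell$ and the chosen neighbour. A vector fixed by $\Z_\ell^\times$ contributes a multiple of $\mathcal N_\ell$.

For $q\in\Sigma$, embed $\pi_q$ in $\mathcal C$ using the other components of $v_0$. It suffices to show that the vectors $v$ of norm at most one which are fixed by the maximal compact subgroup of $T(\Q_q)$ lie in $p^{-c_q}\cO[T(\Q_q)]v_q$ for a fixed $c_q$. If $q$ does not split, they form a bounded subset of a line. If $q$ splits, use the Kirillov model. It gives $v=P(t)v_q$ with $t=\diag(q^{-1},1)$, where the Laurent polynomial $P$ is $\sum_iv(q^i)X^i$ multiplied by a fixed Euler polynomial. Let $v_1$ be the vector whose Kirillov function is $1_{\Z_q^\times}$. The difference of the averages of $v$ over two consecutive compact unipotent subgroups is $v(q^i)t^iv_1$. These groups are pro-$q$, so $|v(q^i)|\le\|v_1\|^{-1}$. Thus the coefficients of $P$ are uniformly bounded.
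\end{proof}

\section{Hermitian modular forms}\label{S:Herm}
\subsection{Fourier coefficients and Hecke operators}
Let $G=\mathrm U(2,2)$ be the quasi-split unitary group of $K/\Q$. Its Siegel parabolic is generated by the elements $m(a)=\diag(a,{}^t\bar a^{-1})$ and $n(b)=\sm1b01$, with $b$ Hermitian. For even $\kappa$, a form of weight $\kappa$ is a holomorphic automorphic form of type $\det^{\kappa/2}\boxtimes\det^{-\kappa/2}$ at infinity. It has an expansion
\[
\mathbf f(\mathbf z,g)=\sum_{\beta\ge0}W_\beta(g)\,e^{2\pi i\,\mathrm{tr}\,\beta\mathbf z}\qquad(g\in G(\A_f)).
\]
We use levels $\cK=\cK_p\cK^p$, where $\cK^p$ is neat and $\cK_p$ consists of the elements of $G(\Z_p)$ lying in the unipotent radical of the standard Borel subgroup modulo some power of $p$. For $g\in G(\A_f^p)$ and $a\in\GL_2(K_p)$, put
\[
c_\beta(\mathbf f;g,a)=|\det a|_K^{-\kappa/2}\,W_\beta(g\,m(a)).
\]
Integrality and congruences of forms refer to all these coefficients, which determine $\mathbf f$. Write $a^*={}^t\bar a$. For $\gamma\in\GL_2(K)$, the coefficients $c_\beta(m(\gamma)g,\gamma a)$ and $c_{\gamma^*\beta\gamma}(g,a)$ differ by the $\kappa/2$-th power of an element of $\Z_p^\times$. So we may always reduce to $a\in\GL_2(\cO_p)$.

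Besides the spherical Hecke operators at split primes, we use three kinds of operators. All of them preserve integrality and congruences.

\smallskip
(i) Let $d=\diag(d_1,d_2)\in\GL_2(K_p)$ with $d_2,d_1/d_2\in\cO_p$. Hida's normalized operator $U_d$ is given by
\begin{equation}\label{E:Up}
c_\beta(U_d\mathbf f;g,a)=\sum_{u\in\cO_p/(d_1/d_2)}c_\beta\big(\mathbf f;g,a\sm1u01d\big)
\end{equation}
if $a^*\beta a\in M_2(\cO_p)$. Otherwise the coefficient is zero.

\smallskip
(ii) Let $w$ lie above $q\in\Sigma$. For non-zero $d\in\cO_w$ put $t(d)=m(\diag(d,1))$; if $q$ splits, $d$ is given the component $1$ at $\bar w$. These elements contract the unipotent radical $N_w$ of a maximal parabolic subgroup $P_w\subset G(\Q_q)$, with modulus $|d|_w^3$. Given a compact open subgroup $N_w^0\subset N_w$ stable under them, put
\[
U_{w,d}=\sum_{u\in N_w^0/t(d)N_w^0t(d)^{-1}}u\,t(d).
\]
This operator acts at level $\cK$ when $\cK_q$ has an Iwahori decomposition with unipotent part $N_w^0$. Every smooth vector fixed by $N_w^0$ is fixed by such a $\cK_q$.

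\smallskip
(iii) For a split prime $\ell$, let $\cK_1(\ell)\subset\GL_4(\Z_\ell)$ consist of the matrices congruent modulo $\ell$ to $\sm A*0D$, with blocks of size two and $\det A=1$. Allowing $\det A=u$ defines the diamond operator $\langle u\rangle$, for $u\in\F_\ell^\times$.

\subsection{Congruences with cusp forms}
\begin{prop}\label{P:cusp}
Let $\mathbf f$ be an integral form of weight $2$ and level $\cK$. Suppose that $c_\beta(\mathbf f;g,a)\equiv0\pmod{p^m}$ for all $g,a$ and all singular $\beta$. Then $\mathbf f$ is congruent modulo $p^m$ to an integral cusp form of level $\cK$ and of some weight $\kappa\ge8$ with $\kappa/2\equiv1\pmod{(p-1)p^m}$.
\end{prop}
\begin{proof}
The argument is standard; compare \cite[\S6]{HLTT}. The locally symmetric variety of level $\cK$ is a union of components of a Shimura variety for $\mathrm{GU}(2,2)$, and we extend $\mathbf f$ by zero. Forms of weight $\kappa$ are sections of $\omega^{\kappa/2}$, where $\omega$ is the Hodge line bundle. We work over the integers of a large finite extension of $\Q_p$ and use the following results of Lan \cite[Theorems 5.2.1.1, 6.2.1.1, 8.2.1.2 and \S6.3]{La1}.
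\begin{itemize}
\item The minimal compactification has a flat projective model $X^*$ on which $\omega$ is ample.
\item It contains an open ordinary locus $X^*_\ord$. Modulo $p^m$, this is open and closed in the non-vanishing locus of the Hasse invariant.
\item There is a smooth partial toroidal compactification $\eta:X_\ord\to X^*_\ord$, whose boundary $D$ is a relative normal crossings divisor, and $R^1\eta_*\cO(-D)=0$.
\end{itemize}
The zero-dimensional cusps of the ordinary locus correspond to the pairs $(g,a)$ with $a\in\GL_2(\cO_p)$. The algebraic expansions there have the coefficients $c_\beta(g,a)$, up to the normalizing units mentioned above \cite{La2}. Every component of the special fibre of $X_\ord$, and of $D$, meets the fibre over such a cusp.

By the $q$-expansion principle, $\mathbf f$ is a section of $\omega$ on $X_\ord$ which vanishes on $D$ modulo $p^m$. Let $\mathcal I$ be the ideal of the closure in $X^*$ of the boundary of the generic fibre. The vanishing of $R^1\eta_*$ shows that $\mathbf f$ defines a section of $\omega\otimes\mathcal I/p^m\mathcal I$ on $X^*_\ord$. Extend it by zero to the rest of the non-vanishing locus of the Hasse invariant.

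The $p^m$-th power of the Hasse invariant lifts canonically modulo $p^m$, with expansion $1$. After multiplication by a high power of this lift, our section extends to $X^*$. It then lifts to a section of $\omega^{\kappa/2}\otimes\mathcal I$, by Serre's vanishing theorem.
\end{proof}

\subsection{Galois representations}
Let $\Pi$ be a cuspidal representation of $G(\A)$ containing a form of weight $\kappa\ge8$. By \cite{Mok} it has a base change to $\GL_4(\A_K)$, which is a sum of Speh representations. By \cite{Ca1,Ca2} and the works cited there, the twist of this base change by $|\cdot|^{1/2}$ corresponds at every finite place to a semisimple representation
\[
R_\Pi:G_K\to\GL_4(\overline\Q_p),\qquad R_\Pi^c\simeq R_\Pi^\vee(1).
\]
It is de Rham, with weights $\kappa/2$, $\kappa/2-1$, $2-\kappa/2$, $1-\kappa/2$ at both embeddings of $K$.

\begin{prop}\label{P:Galois}
\begin{enumerate}
\item Suppose that $\Pi$ has an eigenvector for the $U_d$ with unit eigenvalues $u_1(d_1)u_2(d_2)$. Then above $p$ the representation $R_\Pi$ has a stable flag whose graded characters, starting with the stable line, are
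\[
\psi_1=u_1\e^{\kappa/2},\quad\psi_2=u_2\e^{\kappa/2-1},\quad\psi_3=\psi_2^{-c}\e,\quad\psi_4=\psi_1^{-c}\e .
\]
No character of $G_K$ occurring in $R_\Pi$ restricts to $\psi_2$ at all places above $p$.
\item Suppose that $R_\Pi$ contains no subrepresentation $r\oplus r(1)$ with $r\neq0$. If $\Pi$ has an eigenvector for the $U_{w,d}$ with non-zero eigenvalues $u(d)$, then $R_\Pi|_{G_{K_w}}$ has a stable line with character $d\mapsto|d|_w^2u(d)$.
\item Suppose that the diamond operators act on a non-zero vector of $\Pi^{\cK_1(\ell)}$ by a character $\eta\ne1$. Then $(R_\Pi(\tau)-1)(R_\Pi(\tau)-\eta(\tau)^{\pm1})=0$ for $\tau$ in an inertia group above $\ell$. The sign depends only on the place.
\end{enumerate}
\end{prop}
\begin{proof}
(1) On passing to the Jacquet module, we find that $\Pi_p$ is a subquotient of the principal series of $\mu_1=u_1|\cdot|_K^{(\kappa-1)/2}$ and $\mu_2=u_2|\cdot|_K^{(\kappa-3)/2}$. The semisimplified parameter of the base change at $p$ is therefore $\mu_1\oplus\mu_2\oplus\mu_2^{-c}\oplus\mu_1^{-c}$. This is clear for split $p$. For inert $p$ it is the compatibility of base change with cuspidal supports. One way to see it, valid also for non-tempered $\Pi$, is to compare functional equations. The doubling $\gamma$-factors are multiplicative \cite{LR} and stable \cite{Br}, so they agree at $p$ with those of the base change after every twist by a character. Their zeros and poles determine the characters in the parameter.

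Since the $u_i$ take unit values, the Frobenius slopes equal the Hodge numbers. These are distinct, so weak admissibility gives the flag.

A global character restricting to $\psi_2$ above $p$ would be $\e^{\kappa/2-1}$ times a character of finite order. At a good split prime $q$ its Frobenius eigenvalue would have absolute value $q^{1-\kappa/2}\le q^{-3}$. But $\Pi_q$ is unitary, so all eigenvalues have absolute value at least $q^{-2}$.

(2) The hypothesis implies that the global parameter of $\Pi$ is generic. Its cuspidal constituents are tempered \cite{Ca1}, so $\Pi_q$ lies in a tempered $L$-packet. The character $\mu=|\cdot|_w^{3/2}u$ of $K_w^\times$ occurs in the normalized Jacquet module of $\Pi_q$ along $P_w$. Write $\mu=\mu_0|\cdot|_w^x$ with $\mu_0$ unitary. For a tempered representation, this forces the parameter to contain $\mu_0\boxtimes S_{2x+1}$, where $S_i$ is the $i$-dimensional representation of $\mathrm{SL}_2$. This is Zelevinsky's calculation for split $q$. For non-split $q$ it follows from the compatibility of transfer with Jacquet modules, as in M\oe glin's work \cite{Moe}, \cite[\S3.4]{MoR}. Thus $\mu$ occurs in the kernel of monodromy, and we twist by $|\cdot|_w^{1/2}$.

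(3) The Jacquet module of $\Pi_\ell$ for the partition $(2,2)$ has a constituent $(\pi_1\otimes\eta)\boxtimes\pi_2$ with $\pi_1,\pi_2$ spherical. The representation induced from it is irreducible, because $\eta$ is ramified. So it equals $\Pi_\ell$, and the parameter has no monodromy.
\end{proof}

\section{Construction of the theta lift}\label{S:lift}
\subsection{The set-up}
In this section and the next we fix a family $S$ and a regular point $\chi$ with $\chi(\theta_S)=0$. We enlarge $\cO$ to contain the values of $\chi$.

If the integers $m_n$ tend to infinity slowly enough, then $\chi$ is the limit of characters $\chi_n:\Cl_{S_n}\to(\cO/p^{m_n})^\times$. We may assume that $\chi_n$ agrees on $T(\Q_p)$ with the limit character $\chi_p$. The images in $\Lam_S$ of the elements $\mathcal N_{\ell_n}$ tend to zero, since $\ell_n\to1$. After decreasing $m_n$, Proposition~\ref{P:periods} therefore gives
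\begin{equation}\label{E:vanish}
\chi_n(\theta(bv_0,U))=0\quad\text{for all $b$ and $U\subset U_{S_n}$ as in that proposition.}
\end{equation}

For each $q\in\Sigma$ we choose a place $w\mid q$ such that
\begin{equation}\label{E:w}
H^0(K_w,V_\chi)=0 .
\end{equation}
This is possible because the Frobenius eigenvalues on $V^{I_w}$ have complex absolute value less than $1$, while $\chi_w=1$ for non-split $q$ and $\chi_w\chi_{\bar w}=1$ for split $q$. For $q\in S_n$ we choose either place.

Regard $B$ as a right $K$-vector space. Let $(x,y)$ be the orthogonal projection of $\bar xy$ to $K$. This is a positive definite Hermitian form, with unitary group
\[
H=\{(b,z)\in B^\times\times K^\times:\Nm b=\Nm z\}/\Q^\times,\qquad(b,z)x=bxz^{-1}.
\]
For $x=(x_1,x_2)\in B^2$, let $\langle x\rangle$ be the Gram matrix. We use the Weil representation $\Omega$ of $G\times H$ with trivial splitting characters. It acts on Schwartz functions on $B^2\otimes\A$, and
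\begin{gather*}
\Omega(h)\vp(x)=\vp(h^{-1}x),\qquad\Omega(m(a))\vp(x)=|\det a|_K\,\vp(xa),\\
\Omega(n(b))\vp(x)=\psi(\mathrm{tr}\,b\langle x\rangle)\vp(x),
\end{gather*}
where $\psi$ is the standard additive character. The group $G(\A_f^p)$ preserves functions with $p$-integral values.

Let $Y$ be the set of isotropic $y\in B_p$ for which $yK_p$ is free of rank one. The group $H(\Q_p)$ acts transitively on $Y$, and taking column spaces identifies $Y/K_p^\times$ with $\mathbf P^1(\Q_p)$. Fix $y_0\in Y$ above $\infty$. Its stabilizer is the upper unipotent group, and $y_0u=(\diag(\Nm u,1),\bar u)y_0$ for $u\in K_p^\times$. Put
\[
\xi(u)=\nu(\Nm u)\chi_p(u),
\]
and let $I_\xi$ be the module of continuous $\phi:Y\to\cO$ with $\phi(yu)=\xi(u)\phi(y)$. The formula $\phi^\flat(b)=\chi_p(z)\phi((b,z)y_0)$ identifies $I_\xi$ with the unit ball of $I$. Define
\[
J(\phi)(b,z)=\chi_n(z)\,j(\phi^\flat\otimes v_0)(b)\in\cO/p^{m_n}.
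\]
Then $J$ is an $H(\Q_p)$-equivariant map from $I_\xi$ to functions on $H(\Q)\bs H(\A_f)$.

\subsection{Schwartz functions away from $p$}
We define $\vp^p=\otimes\vp_q$ and a compact open subgroup $U^p=\prod U_q$ of $H(\A_f^p)$.

\smallskip
(a) If $q\notin\Sigma\cup S_n$, then $L_q$ is a self-dual lattice. Put $\vp_q=1_{L_q^2}$ and $U_q=\mathrm{Aut}(L_q)$.

\smallskip
(b) Suppose that $q\in\Sigma\cup S_n$ splits. In dual bases, write $x\in B_q^2$ as a pair $(X,X')$ of $2\times2$ matrices, its components at $\bar w$ and $w$. The action on $X$ identifies $H(\Q_q)$ with $\GL_2(\Q_q)$. Put
\[
\vp_q(x)=1_{U_q}(X)\,1_{M_2(\Z_q)}(X').
\]
For $q\in\Sigma$, the group $U_q$ is a fixed small principal congruence subgroup. For $q\in S_n$, we use bases of $L_q$ and take $U_q=\{h\in\GL_2(\Z_q):\det h\equiv1\bmod q\}$.

\smallskip
(c) Suppose that $q\in\Sigma$ does not split. Let $L_q\supset\cO_K$ be an order of $B_q$ normalized by $K_q^\times$, let $\mathfrak d$ be the different of $K_q$, and fix a large integer $e$. Let $\vp_q$ be the characteristic function of the set
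\[
x_2\in1+q^eL_q,\qquad(x_1,x_1)\in\Z_q,\qquad(x_2,x_1)\in\mathfrak d^{-1}.
\]
This set is compact, because $x_2^\perp$ is an anisotropic line. Put $U_q=\{(b,z):bz^{-1}\in1+q^eL_q\}$.

\smallskip
The group $U^p$ fixes $\vp^p$ and every $J(\phi)$. As $\Sigma$ contains a split prime, $H(\Q)$ meets each conjugate of $U_pU^p$ trivially, for any compact $U_p$. There is a basis $x^0$ of $B\otimes\A_f^p$ such that
\begin{equation}\label{E:x0}
\vp^p(h^{-1}x^0)=1_{U^p}(h)\qquad(h\in H(\A_f^p)).
\end{equation}
Indeed, take a basis of $L_q$ in case (a), $X=X'=1$ in case (b), and $x_1\in L_q\smallsetminus K_q$, $x_2=1$ in case (c).

\begin{lm}\label{L:local}
\begin{enumerate}
\item For $q\in\Sigma$, the function $\vp_q$ is fixed by a suitable $N_w^0$, and $U_{w,d}\vp_q=|d|_w^{-2}\vp_q$.
\item For $\ell\in S_n$, the function $\vp_\ell$ is fixed by $\cK_1(\ell)$. The operator $\langle u\rangle$ acts on it as an element of $\GL_2(\Z_\ell)\subset H(\Q_\ell)$ of determinant $u^{-1}$ modulo $\ell$.
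\end{enumerate}
\end{lm}
\begin{proof}
(1) The group $N_w$ consists of the products $n(b)m\sm1u01$, where $u\in K_w$ and $b$ pairs only with those entries of $\langle x\rangle$ which involve the $w$-component of $x_1$. In both (b) and (c), the condition imposed by $\vp_q$ on that component is exactly that these entries lie in a certain lattice. Define $N_w^0$ by taking $b$ in the dual lattice and $u$ sufficiently small. It fixes $\vp_q$.

We have $\Omega(t(d))\vp_q(x)=|d|_w\vp_q(x_1d,x_2)$. Averaging over the $n(b)$ restores the original lattice condition and gives $|d|_w\vp_q$. The operator $U_{w,d}$ is $|d|_w^{-3}$ times the average over $N_w^0$ of the translate by $t(d)$. The formula follows.

(2) Take the Fourier transform in $X'$. Then $G(\Q_\ell)\simeq\GL_4(\Q_\ell)$ acts on functions of a $2\times4$ matrix $(X\ X'')$ by right translation, twisted by $|\det|$. The function $\vp_\ell$ becomes $1_{U_\ell}(X)1_{M_2(\Z_\ell)}(X'')$, and both assertions are clear.
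\end{proof}

We take $\cK^p$ hyperspecial outside $\Sigma\cup S_n$ and equal to $\cK_1(\ell)$ at $\ell\in S_n$. At $\Sigma$ we take small groups which fix the $\vp_q$ and have the Iwahori decompositions required in \S\ref{S:Herm}.

\subsection{The lift and its Fourier coefficients}
The self-dual lattices of $B_p$ form one orbit under $H(\Q_p)$. For such a lattice $L$ and $x\in B_p^2$, define $\phi_x^L\in I_\xi$ by its values on primitive vectors $y\in L\cap Y$:
\[
\phi_x^L(y)=\begin{cases}\xi((x_1,y))&\text{if }x\in L^2\text{ and }(x_1,y)\in\cO_p^\times,\\0&\text{otherwise.}\end{cases}
\]
Fix one such lattice $L_p$ and put $U_H=\mathrm{Aut}(L_p)U^p$.

\begin{lm}\label{L:lift}
For $\cK_p$ small enough, there is an integral form $\Theta_n$ of weight $2$ and level $\cK$ such that, modulo $p^{m_n}$,
\begin{equation}\label{E:coef}
c_\beta(\Theta_n;g,a)=\sum_{h\in H(\Q)\bs H(\A_f)/U_H}\ \sum_{\substack{x\in B^2\\\langle x\rangle=\beta}}J\big(\phi_{xa}^{h_pL_p}\big)(h^p)\cdot(\Omega(g)\vp^p)(h^{-1}x).
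\end{equation}
\end{lm}
\begin{proof}
Partition $\mathbf P^1(\Q_p)$ into small balls. Modulo $p^{m_n}$ we can then write $\phi_x^{L_p}=\sum_i\vp_i(x)\phi_i$, where the $\phi_i\in I_\xi$ are independent of $x$. Each $\vp_i$ is the characteristic function of a set
\[
\{x\in L_p^2:(x_1,y)\equiv u\bmod p^s\},
\]
with $y\in L_p$ primitive isotropic, $u$ a unit and $s$ large. This function is fixed by the integral $n(b)$, and by the $m(a)$ with $a$ upper unipotent modulo $p^s$. Its Fourier transform is supported on $(L_p+p^{-s}y\cO_p)\times L_p$, where $p^s\langle x\rangle$ is integral. By the Iwahori decomposition, $\vp_i$ is fixed by the group $\cK_p$ of level $p^s$.

With the Gaussian at infinity, the theta series of $\Omega(h)(\vp_i\otimes\vp^p)$ is thus an integral form of weight $2$ and level $\cK$. Multiply it by a lift of $J(\phi_i)(h)$ to $\cO$, and sum over $i$ and representatives $h$. The equivariance of $J$ gives \eqref{E:coef}.
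\end{proof}

Suppose that $\langle x\rangle$ is integral at $p$, and that $y\in Y$ satisfies $(x_1,y)=1$. Then $x_1\cO_p+y\cO_p$ is the unique self-dual lattice containing $x_1$ and $y$. It contains $x_2$ exactly when $(x_2,y)\in\cO_p$. Hence $\sum_L\phi_x^L=\phi_x$, where
\[
\phi_x(y)=\begin{cases}\xi((x_1,y))&\text{if }(x_1,y)\in K_p^\times\text{ and }(x_2,y)\in(x_1,y)\cO_p,\\0&\text{otherwise.}\end{cases}
\]
When $x$ is a basis of $B_p$, the function $\phi_x$ lies in $I_\xi$ and depends continuously on $x$.

The bases of $B$ with a given Gram matrix form a torsor under $H(\Q)$, if there are any. So for non-singular $\beta$, the coefficient \eqref{E:coef} is zero unless $\beta=\langle x\rangle$ and $a^*\beta a$ is integral. In that case
\begin{equation}\label{E:nonsing}
c_\beta(\Theta_n;g,a)\equiv\sum_{h\in H(\A_f^p)/U^p}J(\phi_{xa})(h)\cdot(\Omega(g)\vp^p)(h^{-1}x).
\end{equation}

\begin{prop}\label{P:singular}
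The singular coefficients of $\Theta_n$ vanish modulo $p^{m_n}$.
\end{prop}
\begin{proof}
The vector $x=0$ contributes nothing. Let $\langle x\rangle$ have rank one. Since $B$ is anisotropic, $x$ spans a line $b_0K$ with $b_0\in B^\times$. The stabilizer of $x$ in $H$ is identified with $T$ by $z\mapsto(b_0zb_0^{-1},z)$.

Write $xa=(b_0s_1,b_0s_2)$ with $s_i\in K_p$. If some $\phi_{xa}^L$ is non-zero, then $s_1\in K_p^\times$, $s_2\in s_1\cO_p$ and $\Nm(b_0s_1)\in\Z_p$. The group $T(\Q_p)$ acts simply transitively on
\[
Y'=\{y\in Y:(b_0s_1,y)=1\},
\]
as one sees by projecting to $b_0^\perp$. Each $y\in Y'$ lies in exactly one self-dual lattice containing $b_0s_1$. Therefore the lattices $L$ with $\phi^L_{xa}\ne0$ form a single $T(\Q_p)$-orbit. Fix one of them, with stabilizer $C$. Then $L\cap Y'$ is a single $C$-orbit, on which $\phi_{xa}^L=1$. It follows that $\phi'=b_0^{-1}(\phi_{xa}^L)^\flat$ is supported on $Cg_1\infty$ for a suitable choice of $g_1$, and that up to a unit $\phi'(tg_1)=\chi_p(t)$ for $t\in C$.

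Now group the terms of \eqref{E:coef} according to the class of $h^p=(b,z_0)$ in $T(\A_f^p)\bs H(\A_f^p)/U^p$. Let $U\subset T(\A_f^p)$ be the stabilizer of $h^pU^p$. It fixes $b_0^{-1}bv_0$. It is contained in $U_{S_n}$, because $(b_0zb_0^{-1},z)$ has determinant $\bar z/z$. The contribution of this class is an integral multiple of
\[
\sum_{z\in T(\Q)\bs T(\A_f)/CU}\chi_n(z)\,j(\phi'\otimes b_0^{-1}bv_0)(z).
\]
Up to a unit this is $\chi_n(\theta(b_0^{-1}bv_0,U))$, which vanishes by \eqref{E:vanish}.
\end{proof}

\begin{prop}\label{P:nonzero}
Some coefficient of $\Theta_n$ has valuation bounded independently of $n$.
\end{prop}
\begin{proof}
For $x=(y_0,\sm0{-1}10y_0)$, the definition shows that $\phi_x^\flat$ is a unit multiple of $\phi_0$. The same holds after scaling $x$ by a power of $p$ to make $\langle x\rangle$ integral. The translates of $\phi_0$ by the image of $H(\Q_p)$ span a dense subspace of $I$, and the image of $H(\A_f)$ in $PB(\A_f)$ contains $T(\A_f)$. So \eqref{E:nonzero} implies that, after translating $x$ by $H(\Q_p)$, we have
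\[
j(\phi_x^\flat\otimes v_0)(b)\ne0\quad\text{for some }h_1=(b,z)\in H(\A_f^p).
\]
By continuity we may assume that $x\in B^2$. None of these choices depends on $n$.

Choose $a'\in\GL_2(K\otimes\A_f^p)$ with $xa'=h_1x^0$. By \eqref{E:x0} and \eqref{E:nonsing},
\[
c_{\langle x\rangle}(\Theta_n;m(a'),1)\equiv|\det a'|_K\,\chi_n(z)\,j(\phi_x^\flat\otimes v_0)(b),
\]
and the first two factors are units.
\end{proof}

\subsection{Hecke eigenvalues}
\begin{prop}\label{P:eigen}
Modulo $p^{m_n}$, the form $\Theta_n$ is an eigenvector, with the following eigenvalues.
\begin{enumerate}
\item At split primes outside $\Sigma\cup\{p\}\cup S_n$, they are those of the representation $(V\otimes\chi_n^{-1})\oplus1\oplus\e$.
\item $U_d$ acts by $\nu(\Nm d_1)\chi_p(d_1)^{-1}$.
\item $U_{w,d}$ acts by $|d|_w^{-2}$, and the diamond operators at $\ell\in S_n$ act by $\chi_n^{\pm1}|_{\F_\ell^\times}$.
\end{enumerate}
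\end{prop}
\begin{proof}
Part (1) is the unramified theta correspondence for $\GL_2\times\GL_4$ \cite{Ho}. Each spherical operator of $\GL_4$ acts on $1_{M_{2\times4}(\Z_q)}$ as a spherical operator of $\GL_2$ with coefficients in $\Z[1/q]$, and the effect on Satake parameters is to adjoin $q^{\pm1/2}$. The twist is by $\chi_n^{-1}$, since a central element $m(u)$ acts on Schwartz functions as $(1,u)\in H$, and hence on $\Theta_n$ by $\chi_n(u)^{-1}$.

For (2), the definition of $\phi_x$ gives
\[
\sum_{u\in\cO_p/(d_1/d_2)}\phi_{(x_1d_1,\,(x_2+x_1u)d_2)}=\xi(\bar d_1)\phi_x .
\]
Now use \eqref{E:Up}, \eqref{E:nonsing} and Proposition~\ref{P:singular}. Part (3) follows from Lemma~\ref{L:local} and \eqref{E:nonsing}.
\end{proof}

By Propositions~\ref{P:cusp} and~\ref{P:singular}, $\Theta_n$ is congruent to a cusp form of a weight $\kappa_n\ge8$ with $\e^{\kappa_n/2}\to\e$. The operators of Proposition~\ref{P:eigen} generate a finite commutative $\cO$-algebra acting on the integral cusp forms of this weight and level. By Proposition~\ref{P:nonzero}, their eigenvalues define a homomorphism from this algebra to $\cO/p^{m_n-c_1}$, with $c_1$ independent of $n$. Localize the algebra at the corresponding maximal ideal.

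The operators $U_d$ and $U_{w,d}$ are now invertible. So in each cuspidal representation, the space on which the localized algebra acts embeds in the Jacquet module at $\Sigma\cup\{p\}$. That module has bounded length, and these operators act by scalars on its irreducible subquotients. The remaining operators are semisimple. Hence the nilradical has nilpotency index bounded independently of $n$.

Let $\TT_n$ be the reduced quotient. After decreasing $m_n$ once more, still with $m_n\to\infty$, we obtain
\begin{equation}\label{E:T}
\TT_n\longrightarrow\cO/p^{m_n}
\end{equation}
with the eigenvalues of Proposition~\ref{P:eigen}.

\section{Construction of Selmer classes}\label{S:class}
\begin{thm}\label{T:class}
Let $\chi$ be a regular point of a family $S$. If $\chi(\theta_S)=0$, then $\Sel(\chi)\neq0$.
\end{thm}
The proof occupies this section.

\subsection{A representation over a valuation ring}
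The local ring $\TT_n$ embeds in $\prod_{x\in\mathcal X_n}\overline\Q_p$, where $\mathcal X_n$ is a finite set of systems of eigenvalues. Each $x$ occurs in a cuspidal representation, whose Galois representation we denote by $R_x$. Put $R_n=\prod_xR_x$. By Chebotarev's theorem its characteristic polynomials have coefficients in $\TT_n$, and \eqref{E:T} maps them to those of $(V\otimes\chi_n^{-1})\oplus1\oplus\e$. Let $\cA_n=\TT_n[R_n(G_K)]$.

\begin{lm}\label{L:bounded}
The $\TT_n$-module $\cA_n$ is spanned by a number of elements of $R_n(G_K)$ which is bounded independently of $n$.
\end{lm}
\begin{proof}
Let $K'/K$ be the field cut out by $T_f/\varpi$. The group $R_n(G_{K'})$ is pro-$p$, and $R_n$ is ramified at a bounded number of primes. By class field theory, $R_n(G_K)$ has a bounded number of topological generators. Every word in them satisfies a monic quartic equation over $\TT_n$, and $\cA_n$ satisfies the polynomial identities of $4\times4$ matrices. By Shirshov's height theorem, words of bounded length span the algebra which they generate. This algebra is finite over $\cO$, hence closed, so it is $\cA_n$.
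\end{proof}

Let $\TT$ and $\cA$ be the ultraproducts of the $\TT_n$ and the $\cA_n$. The limit of \eqref{E:T} is a homomorphism $\TT\to\cO$; call its kernel $\fP$. The ring $\TT$ is contained in the ultraproduct of the rings $\prod_{\mathcal X_n}\overline\Q_p$. Choose a prime ideal of this larger ring which is disjoint from $\TT\smallsetminus\fP$. The quotient by it is an algebraically closed field $F$. It is the ultraproduct of copies of $\overline\Q_p$ for an ultrafilter on the set of pairs $(n,x)$, and ``almost all $x$'' will refer to this ultrafilter. We obtain
\[
R:\cG\to\GL_4(F).
\]
By Lemma~\ref{L:bounded}, a stable subspace of $R$ is an ultraproduct of stable subspaces of the $R_x$. In particular $R$ is semisimple.

Choose a valuation ring $\cV$ of $F$ dominating the image of $\TT_\fP$. Its residue field $\bar F$ contains $E$. The image $\cA_\cV$ of $\cA\otimes_\TT\cV$ in $M_4(F)$ is finite over $\cV$. So every subrepresentation of $R$ has a stable lattice, which is free over $\cV$. By the Brauer--Nesbitt theorem, the semisimplified reduction of $R$ is
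\begin{equation}\label{E:red}
(V_\chi\oplus1\oplus\e)\otimes\bar F .
\end{equation}

\begin{lm}\label{L:R}
\begin{enumerate}
\item At each place above $p$, $R$ has a stable flag whose graded characters reduce to $V_\chi^+,1,\e,V_\chi^-$, in this order.
\item No character occurring in $R$ has trivial reduction.
\item Let $w$ be the chosen place above $q\in\Sigma$. Then $R$ has a $G_{K_w}$-stable line reducing to $1$, and a one-dimensional $G_{K_{\bar w}}$-quotient reducing to $\e$.
\item Let $\tau$ generate tame inertia at a place above $S$. Then $(R(\tau)-1)(R(\tau)-\zeta)=0$ for some $\zeta\in\cV$ whose reduction is not $1$.
\end{enumerate}
\end{lm}
\begin{proof}
Part (1) follows from Propositions~\ref{P:Galois}(1) and~\ref{P:eigen}(2).

A character in $R$ comes from a character in $R_x$ for almost all $x$. At each place above $p$ the latter is one of the $\psi_i$, with $i$ the same for almost all $x$. If the reduction is trivial, then (1) and (R2) force $i=2$ at every such place. This contradicts Proposition~\ref{P:Galois}(1), and proves (2).

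Suppose that almost all $R_x$ contain a representation $r\oplus r(1)$. By \eqref{E:red}, $r$ would give a character of $R$ with trivial reduction, contrary to (2). So Proposition~\ref{P:Galois}(2) applies to almost all $x$. With Proposition~\ref{P:eigen}(3) it gives the line in (3), and conjugate self-duality gives the quotient.

Part (4) follows from (R1) and Propositions~\ref{P:Galois}(3) and~\ref{P:eigen}(3).
\end{proof}

\subsection{The extension}
By Burnside's theorem, some $a\in\cA_\cV$ acts on the three constituents in \eqref{E:red} as $0,1,0$. Its characteristic polynomial has exactly one root reducing to $1$. Let $v\in F^4$ be an eigenvector for this root, and put $\mathcal M=\cA_\cV v$.

The reduction $\overline{\mathcal M}$ is generated by a vector fixed by $a$. Hence all its simple quotients are trivial. Since $1$ occurs only once in \eqref{E:red}, $\overline{\mathcal M}$ has a unique maximal submodule. That submodule is non-zero by Lemma~\ref{L:R}(2). Therefore $\overline{\mathcal M}$ has a quotient which is a non-split extension
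\begin{equation}\label{E:ext}
0\to V'\otimes\bar F\to\mathcal E\to\bar F\to0,\qquad V'=V_\chi\ \text{ or }\ V'=E(1).
\end{equation}
Let $V''$ be the other one of $V_\chi$ and $E(1)$. Add to $\mathcal M$ a stable lattice in a complement of $\mathcal M\otimes F$. We get a reduction $\bar R$ of $R$ which has a filtration with graded pieces $\mathcal E$ and $V''\otimes\bar F$.

We now examine the class of \eqref{E:ext} locally.

\smallskip
\emph{Places above $p$.} By Lemma~\ref{L:R}(1), $\bar R$ has a locally stable plane with constituents $V_\chi^+$ and $1$. By (R2), the subspace which it induces in $\mathcal E$ maps onto $\bar F$. It meets $V'\otimes\bar F$ in $V_\chi^+\otimes\bar F$ if $V'=V_\chi$, and in zero if $V'=E(1)$. So the class vanishes in the cohomology of $V_\chi^-$ in the first case, and is locally trivial in the second.

\smallskip
\emph{The chosen place $w$ above $q\in\Sigma$.} By Lemma~\ref{L:R}(3), $\bar R$ has a non-zero $G_{K_w}$-invariant vector. By \eqref{E:w}, neither $V'$ nor $V''$ has one. Hence $\mathcal E$ has one, and it splits \eqref{E:ext} at $w$.

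\smallskip
\emph{The place $\bar w\neq w$.} By \eqref{E:w} and conjugation, $H^0(K_{\bar w},V_\chi^\vee(1))=0$. If $V'=V_\chi$, local duality then shows that every class at $\bar w$ is unramified. If $V'=E(1)$, we use that $\bar R$ has $\e$ as a local quotient, while $V''=V_\chi$ does not. So $\mathcal E$ has this quotient, and \eqref{E:ext} splits at $\bar w$.

\smallskip
\emph{Places above $S$.} Suppose that $V'=E(1)$. Then $\tau$ is unipotent on $\mathcal E$, so $\tau-\zeta$ is invertible there. By Lemma~\ref{L:R}(4), $\tau$ acts trivially.

\subsection{Proof of Theorem~\ref{T:class}}
A cocycle for \eqref{E:ext} is the restriction to $\cG$ of an $\cO$-linear map $\cA/\fP\cA\to V'\otimes\bar F$. Expand it in a basis of $\bar F$ over $E$. Only finitely many components are non-zero, and at least one of them is a non-zero class $\mathbf c\in H^1(\cG,V')$. It satisfies the local conditions just found.

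By Lemma~\ref{L:bounded}, $\cA/\fP\cA$ is finite over $\cO$, and its reduction modulo $p^m$ is the ultraproduct of the finite rings $\cA_n\otimes_{\TT_n}\cO/p^m$. So a multiple of the cocycle is, modulo each $p^m$, a limit of continuous cocycles factoring through $R_n(G_K)$. Thus $\mathbf c$ is admissible.

Suppose that $V'=E(1)$. By Kummer theory, a multiple of $\mathbf c$ is, modulo each $p^m$, a limit of elements of $K^\times\otimes\cO/p^m$ whose divisors are supported above $\Sigma\cup\{p\}\cup S_n$. The local conditions show that the valuations at these places vanish as well. The group of elements with trivial divisor has order bounded independently of $m$, since $\cO_K^\times$ and the class group are finite. Hence $\mathbf c=0$, a contradiction.

So $V'=V_\chi$, and $\mathbf c$ is a non-zero element of $\Sel(\chi)$.\qed

\section{The induction argument}\label{S:main}
\subsection{Preliminaries}
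By a \emph{divisor} of a family $S$ we mean a prime ideal of height one in $\Lam_S[1/p]$.

\begin{lm}\label{L:points}
Let $P$ be a divisor of a non-empty family $S$. There is $\sigma\in\Gamma_S$, transcendental over $E$ modulo $P$, such that the points $\chi$ on $P$ for which $\chi(\sigma)$ is an element of infinite order of $\Z_p^\times$ are Zariski dense on $P$.
\end{lm}
\begin{proof}
Write $P=(g)$, with $g\in\Lam_S$ not divisible by $\varpi$. The reduction $\bar g$ has finitely many prime factors. As $\Gamma_S$ has rank at least two, its primitive elements $\gamma$ give infinitely many non-associated primes $\gamma-1$. So $\bar g$ remains non-zero modulo one of them. Repeating this, we find a decomposition $\Gamma_S=\Gamma'\times\Z_p$ such that $g$ is non-zero modulo the maximal ideal of $\cO[[\Gamma']]$.

By Weierstrass preparation, $\Lam_S/(g)$ is finite and free over $\cO[[\Gamma']]$. Take any $\sigma\ne1$ in $\Gamma'$. The characters $\Gamma'\to1+2p\Z_p$ which are non-trivial on $\sigma$ are Zariski dense, and so are the points above them.
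\end{proof}

\begin{lm}\label{L:descent}
Let $S\subset S'$ be families, with new variables $z_i$, and let $\chi$ be a regular point of $S$.
\begin{enumerate}
\item Every divisor of $S'$ through $\chi'$ is regular or is one of the $(z_i)$.
\item Suppose that $\Delta_S\ne0$. Then no $z_i$ divides $\theta_{S'}\Delta_{S'}$. If $\ord_{P}\Delta_{S'}=2\,\ord_{P}\theta_{S'}$ for every regular divisor $P$ through $\chi'$, then $(\Delta_S)=(\theta_S^2)$ in the local ring at $\chi$.
\end{enumerate}
\end{lm}
\begin{proof}
Near $\chi'$, the non-regular locus is the union of the hyperplanes $z_i=0$. This proves (1). By \eqref{E:Delta} and \eqref{E:theta}, setting all $z_i$ to zero turns $\Delta_{S'}$ and $\theta_{S'}$ into $e^2\Delta_S$ and $e\theta_S$, for a common $e\ne0$. These elements are non-zero, which gives the first assertion of (2). Under the further hypothesis, $\Delta_{S'}$ and $\theta_{S'}^2$ therefore differ by a unit at $\chi'$. We set the $z_i$ to zero and cancel $e^2$.
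\end{proof}

\subsection{The main theorem}
The following proposition will be proved in \S\ref{SS:proof}.

\begin{prop}\label{P:key}
Let $S$ be a non-empty family with $\Delta_S\ne0$, and let $P$ be a regular divisor of $S$. Then $\ord_P\Delta_S=2\,\ord_P\theta_S$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{T:A}]
Every point of the empty family is regular, by Lemma~\ref{L:image}(1).

We first show that $\Delta_\emptyset\neq0$. Otherwise $s(0)=2m>0$, by Proposition~\ref{P:parity}. Using \eqref{E:nonzero}, choose a non-trivial character $\chi:\Gamma\to1+2p\Z_p$ with $s(\chi)=2m$ and $\chi(\theta_\infty)\ne0$. Let $S'$ be given by Proposition~\ref{P:choice}, and work in the local ring at $\chi'$. Then $\Delta_{S'}$ vanishes at $\chi'$ to order exactly $2m$; in particular it is non-zero.

Put $\mathfrak z=(z_1,\dots,z_m)$. The matrix of $C_{S'}$ has size $2m$ and has corank $2m$ at $\mathfrak z$. So its entries lie in $\mathfrak z$, and $\Delta_{S'}\in\mathfrak z^{2m}$. By Proposition~\ref{P:key} and Lemma~\ref{L:descent}(1),
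\[
\Delta_{S'}=(\text{unit})\cdot\theta_{S'}^2\prod_iz_i^{n_i}
\]
for some integers $n_i$. We have $\theta_{S'}\notin\mathfrak z$ by \eqref{E:theta}, so $\sum n_i\ge2m$. But $\theta_{S'}$ vanishes at $\chi'$, because the Euler factors $e_{\fl'_i}$ vanish at $\chi$. Thus $\Delta_{S'}$ vanishes to order at least $2m+2$, a contradiction.

Now let $\chi$ be any point of the empty family. Let $S'$ consist of one auxiliary prime, which exists by Lemma~\ref{L:image}(2). Proposition~\ref{P:key} and Lemma~\ref{L:descent}(2) give $(\Delta_\emptyset)=(\theta_\infty^2)$ at $\chi$. The theorem follows from property (d) of \S\ref{SS:complex}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{C:A} and~\ref{C:B}]
The first is immediate from Weierstrass preparation. For the second, let $\chi$ have finite order. Since $p\nmid N$, the ordinary and Bloch--Kato local conditions for $V_\chi$ coincide. So $s(\chi)=\dim H^1_f(K,V_\chi)$, and complex conjugation allows us to replace $V_\chi$ by $V\otimes\chi$. The determinant $\Delta_\emptyset$ vanishes at $\chi$ to order at least $s(\chi)$, and is non-zero there if $s(\chi)=0$. Now apply Theorem~\ref{T:A} and the interpolation formula.
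\end{proof}

\subsection{Proof of Proposition~\ref{P:key}}\label{SS:proof}
By Proposition~\ref{P:parity} we have $s(P)=2m$. We argue by induction on $m$, for all families at once.

\smallskip
\emph{The case $m=0$.} Here $\Delta_S\notin P$. There is a regular point $\chi$ on $P$ with $\Sel(\chi)=0$. Theorem~\ref{T:class} gives $\chi(\theta_S)\ne0$, so $\theta_S\notin P$.

\smallskip
Suppose from now on that $m\geq1$. Let $\sigma$ be as in Lemma~\ref{L:points}. Choose a regular point $\chi$ on $P$ such that $\chi(\sigma)\in\Z_p^\times$ has infinite order, $s(\chi)=2m$, and no prime factor of $\theta_S\Delta_S$ other than $P$ passes through $\chi$. Let $S'$ be given by Proposition~\ref{P:choice}. By Lemma~\ref{L:descent}, $\Delta_{S'}\neq0$, and every prime factor of $\theta_{S'}\Delta_{S'}$ through $\chi'$ is regular.

\smallskip
\emph{The case $m=1$.} The element $\Delta_{S'}$ vanishes at $\chi'$ to order exactly two. Let $g$ be one of its prime factors in the local ring at $\chi'$. The corank at $(g)$ is positive and even, so $g^2$ divides $\Delta_{S'}$. Hence $(\Delta_{S'})=(g^2)$. By the case $m=0$, every prime factor of $\theta_{S'}$ at $\chi'$ divides $\Delta_{S'}$. So $(\theta_{S'})=(g^i)$ for some $i\ge0$.

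Put $e=e_{\fl'_1}$ and set $z_1=0$. By \eqref{E:Delta} and \eqref{E:theta},
\begin{equation}\label{E:last}
(e^2\theta_S^2)=(e^2\Delta_S)^i
\end{equation}
in the local ring at $\chi$. By Proposition~\ref{P:choice}(1), $e$ vanishes at $\chi$. It does not lie in $P$, because $\sigma$ is transcendental modulo $P$. So $e$ has a prime factor at $\chi$ which divides neither $\theta_S$ nor $\Delta_S$. Comparing the orders of the two sides of \eqref{E:last} at this prime gives $i=1$. Hence $(\theta_S^2)=(\Delta_S)$ at $\chi$, and in particular at $P$.

\smallskip
\emph{The case $m\ge2$.} By Proposition~\ref{P:choice}(2), the entries of the matrix of $C_{S'}$ include $m$ members of a regular system of parameters at $\chi'$. They cannot all lie in a prime of height one. So $s(P')<2m$ for every divisor $P'$ through $\chi'$. The induction hypothesis applies to all regular divisors through $\chi'$, and Lemma~\ref{L:descent}(2) gives $(\Delta_S)=(\theta_S^2)$ at $\chi$. Localizing at $P$ completes the induction.\qed

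\end{document}
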